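\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[top=2.5cm, bottom=2.7cm, left=2.8cm, right=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbf{G}_m}
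\newcommand{\Ho}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}

\begin{document}

\title[Norm maps on $R$-equivalence classes]{Non-existence of norm maps on the $R$-equivalence classes\\ of a semisimple group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When $G$ is a torus, a group $\SL_1(A)$, or the spinor group of a quadratic form, the groups of $R$-equivalence classes $G(F)/R$ admit norm maps for finite field extensions. We show that this is not so for semisimple groups in general. We construct a semisimple group $G$ over a field $K$, a quadratic extension $L/K$ with Galois group $\{1,\sigma\}$, and a point $y\in G(L)$ such that $y\cdot\sigma(y)$ is not $R$-equivalent over $L$ to any $K$-point. One can take $K=\mathbb{R}(x_1,\dots,x_n)$ and $L=\mathbb{C}(x_1,\dots,x_n)$.

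The obstruction is an unramified cohomology class of degree $3$. It also shows that the Chow group of zero-cycles of a smooth compactification of a semisimple group need not be generated by rational points.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{s:intro}

Consider a connected reductive group $G$ over a field $K$, and a field extension $F/K$. Two points of $G(F)$ are called {\em $R$-equivalent} if they are the values at $0$ and $1$ of a rational map $\mathbb{A}^1_F\dashrightarrow G_F$. The equivalence classes form a group $G(F)/R$. It is trivial when the variety $G$ is rational, and since the work of Colliot-Th\'el\`ene and Sansuc \cite{CTS} it has been the main tool for proving that an algebraic group is not rational.

In the cases where the functor $F\mapsto G(F)/R$ has been computed, the answer is expressed through Galois cohomology or $K$-theory. As a result the functor acquires structures that are not visible in its definition. The basic problems of the subject ask whether these structures are always present; for surveys see \cite{Gille-Bourbaki}, \cite{Gille-lectures} and \cite{CT-notes}. This paper is about one of them, the norm map.

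\begin{question}\label{q:main}
Let $G$ be a reductive $K$-group. Can one attach to every finite separable extension $L/F$ of fields containing $K$ a map
\[ N_{L/F}\colon G(L)/R\to G(F)/R\]
in such a way that, whenever $L/F$ is Galois,
\begin{equation}\label{e:main}
\Res_{L/F}\big(N_{L/F}(x)\big)=\prod_{\gamma\in\Gal(L/F)}\gamma(x)\quad\text{for all } x\in G(L)/R\,?
\end{equation}
\end{question}

Since $G(L)/R$ is not known to be abelian, we allow the product in \eqref{e:main} to be taken in any order. Formula \eqref{e:main} holds for corestriction in Galois cohomology, for the norm in $K$-theory, and for any presheaf with transfers in the sense of Voevodsky.

The answer is positive for a torus $T$, because $T(F)/R\cong\Ho^1(F,S)$ for a flasque torus $S$; see \cite{CTS}. It is positive for $G=\SL_1(A)$, because then $G(F)/R\cong SK_1(A_F)$ by a theorem of Voskresenski\u{\i} \cite{Vos}. Chernousov and Merkurjev \cite{CM98,CM01} obtained descriptions of the same kind for special unitary groups and for spinor groups of quadratic forms, and Merkurjev \cite{Me96} did so for adjoint classical groups. We prove that in general the answer is negative.

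\begin{theorem}\label{t:main}
Let $\ell/k$ be a quadratic extension of fields of characteristic $0$, with Galois group $\{1,\sigma\}$. There exist a finitely generated extension $K/k$ for which $L=K\otimes_k\ell$ is a field, a semisimple $K$-group $G$ of type $D_4+12A_1$, and a point $y\in G(L)$ with the following property. The class of $y\cdot\sigma(y)$ in the largest abelian quotient of $G(L)/R$ does not come from $G(K)$.

In particular, no map $N_{L/K}\colon G(L)/R\to G(K)/R$ satisfies \eqref{e:main}.
\end{theorem}

Restriction of scalars then gives examples over rational function fields.

\begin{corollary}\label{c:rational}
For every quadratic extension $\ell/k$ of characteristic $0$, there exist an integer $n$ and a semisimple group over $k(x_1,\dots,x_n)$ that has no norm map satisfying \eqref{e:main} for the extension $\ell(x_1,\dots,x_n)/k(x_1,\dots,x_n)$.
\end{corollary}

A natural way to look for norm maps is to compare $G(F)/R$ with the Chow group of zero-cycles of degree $0$ on a smooth compactification of $G$, which does have them. For tori of dimension at most $3$ the two groups are isomorphic, by a theorem of Merkurjev \cite{Me08a}. For our group the comparison fails in a strong sense.

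\begin{theorem}\label{t:cycles}
The group $G$ of Theorem \ref{t:main} can be chosen so that, for every smooth projective compactification $X$ of $G$, the group $\CH_0(X)$ is not generated by the classes of $K$-points.
\end{theorem}

We deduce both theorems from a general link between Question \ref{q:main} and the norm principle. Let $f$ be a homomorphism from a reductive $F$-group $G$ to a torus. One says that the {\em norm principle} holds for $f$ and a finite separable extension $F'/F$ if
\[ N_{F'/F}\big(f(G(F'))\big)\subseteq f(G(F)).\]
Gille \cite{Gille97} and Merkurjev \cite{Me95} proved norm principles for $R$-trivial points. Barquero and Merkurjev \cite{BM} proved the norm principle when the Dynkin diagram has no component $D_n$ ($n\geqslant4$), $E_6$ or $E_7$. For the extended Clifford groups of quadratic forms, see Bhaskhar, Chernousov and Merkurjev \cite{BCM} and Scavia \cite{Scavia}.

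A norm map on $G(F)/R$ does not by itself give the norm principle for $G$, since $R$-equivalence forgets the value of $f$. We show that the value can be recovered, modulo squares, after enlarging $G$ by factors of type $A_1$. To state this precisely, let $H$ be a semisimple group with a central subgroup $\mu_2^r$. We set
\begin{equation}\label{e:hat}
C=\Gm^r,\qquad \wh H=(H\times C)/\mu_2^r,\qquad f\colon \wh H\to C,\quad (h,c)\mapsto c^2 .
\end{equation}
Thus $\ker f=H$, and $C$ is also a central subgroup of $\wh H$, on which $f$ is the squaring map.

\begin{theorem}[Theorem \ref{t:reduction}]\label{t:reduction-intro}
Let $L_1/K_1$ be a quadratic extension of characteristic $0$ with $\sqrt{-1}\in L_1$, and let $H$ and $f$ be as in \eqref{e:hat}, defined over $K_1$. Assume that the norm principle fails for $f$ and $L_1/K_1$. Then over the rational function field $K=K_1(a,b)$ there is a semisimple group $G$ satisfying the conclusions of Theorems \ref{t:main} and \ref{t:cycles} for $L=L_1(a,b)$. Its Dynkin diagram is that of $H$ together with $6r$ components $A_1$.
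\end{theorem}

To apply Theorem \ref{t:reduction-intro} we need a suitable group $H$. In Proposition \ref{p:D4} we obtain one of inner type $D_4$. It is built from a class in $\Ho^1$ of a maximal torus which becomes trivial in the ambient group, while its double does not. Gille \cite[Appendix B]{BR} found classes with this property in a group of type $E_8$. Like him, we twist by a torsor under a finite abelian subgroup over a field of iterated Laurent series.

\begin{remark}
The group of Theorem \ref{t:main} is neither simply connected nor absolutely almost simple. We do not decide Question \ref{q:main} under either of these additional hypotheses.
\end{remark}

Here is the plan of the paper.

Section \ref{s:laurent} contains a lemma on points of reductive groups over Laurent series. In Section \ref{s:quaternion} we attach to three quaternion algebras a reductive group with an unramified invariant of degree $3$. In Section \ref{s:reduction} we use this group to prove Theorem \ref{t:reduction-intro}.

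In Section \ref{s:torus} we construct a torsor under a $4$-dimensional torus that is not killed by $2$. From it we obtain the group $H$ in Section \ref{s:D4}. Theorems \ref{t:main} and \ref{t:cycles} and Corollary \ref{c:rational} are proved in Section \ref{s:proofs}.

\subsection*{Notation}
From now on all fields have characteristic $0$, and reductive groups are connected. We write $\Ho^n(F)$ for $\Ho^n(F,\Z/2\Z)$, and $(c_1,\dots,c_n)\in\Ho^n(F)$ for the cup product of the classes of $c_1,\dots,c_n\in F^\times$. The cohomology of a torus is written additively. We denote by $R_{L/K}$ the Weil restriction of scalars, and by $J^\Theta$ the subgroup of $J$ fixed by a set of automorphisms $\Theta$.

\section{Reductive groups over Laurent series}
\label{s:laurent}

This section records a standard consequence of Bruhat--Tits theory, in the form in which we shall use it. Let $J$ be a reductive group over a field $\kappa$. The Cartan decomposition says that every $g\in J(\kappa((x)))$ can be written as
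\begin{equation}\label{e:cartan}
g=g_1\,\chi(x)\,g_2,\qquad g_1,g_2\in J(\kappa[[x]]),
\end{equation}
where $\chi\colon\Gm\to J$ is a cocharacter defined over $\kappa$; see \cite[Section 4.4]{BT} or \cite{AHH}.

\begin{lemma}\label{l:laurent}
Let $f\colon J\to C$ be a homomorphism to a split $\kappa$-torus, and let $g\in J(\kappa((x)))$ be such that $f(g)\in C(\kappa)$.
\begin{enumerate}
\item[\rm(a)] We have $f(g)\in f(J(\kappa))$.
\item[\rm(b)] Let $\theta$ be a $\kappa$-automorphism of $J$ with $\theta^2=1$ and $f\circ\theta=f$. Assume that $(\ker f)^\theta$ has no nontrivial cocharacter over $\kappa$, and that $g(-x)=\theta(g(x))$. Then $g\in J(\kappa[[x]])$. Consequently $g(0)\in J^\theta(\kappa)$ and $f(g(0))=f(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $f$ to \eqref{e:cartan} and compare valuations. We find that $f\circ\chi$ is trivial. Hence $f(g)=f(g_1g_2)$, and since this element is constant, it equals $f(g_1(0)g_2(0))$. This proves (a).

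For (b), we may conjugate $\chi$ by $g_1(0)$ and assume that $g_1(0)=1$. Let $V$ be a representation of $J$ and let $n\in\Z$. The image of
\[V[[x]]\cap x^{-n}g\,V[[x]]\]
in $V$ is the sum of the weight spaces of $\chi$ of weight $\leqslant n$. So the filtrations that $\chi$ defines on the representations of $J$ depend only on $g$, and they do not change when $g(x)$ is replaced by $g(-x)$. As $g(-x)=\theta(g(x))$, the cocharacters $\chi$ and $\theta\circ\chi$ define the same filtrations.

It follows that they define the same parabolic subgroup, with unipotent radical $U$ say, and that $\theta\circ\chi=u\chi u^{-1}$ for a unique $u\in U(\kappa)$; see \cite[Chapter IV, Section 2]{Saavedra}. The group $U$ is $\theta$-stable, and uniqueness gives $\theta(u)=u^{-1}$. Let $u'$ be the unique square root of $u$ in $U(\kappa)$. Then $\theta(u')=u'^{-1}$, so $u'\chi u'^{-1}$ is a cocharacter of $(\ker f)^\theta$. By assumption it is trivial. Therefore $\chi$ is trivial and $g\in J(\kappa[[x]])$.
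\end{proof}

\section{An invariant attached to three quaternion algebras}
\label{s:quaternion}

Here we construct, for a given scalar $\lambda$, a reductive group with a point whose $R$-equivalence class remembers $\lambda$ modulo squares. The invariant that we use is an analogue in degree $3$ of the unramified Brauer class on a product of three quadratic norm forms, studied in \cite{CT14}.

\begin{construction}\label{con:J}
Let $L$ be a field containing $\sqrt{-1}$, and let $a,b,\lambda\in L^\times$. Let $Q_1,Q_2,Q_3$ be the quaternion $L$-algebras with symbols
\[ (\lambda,a),\qquad (b,a),\qquad (\lambda b,a),\]
respectively. Their Brauer classes add up to $0$. We set
\[ J_\lambda=\big\{(q_1,q_2,q_3)\in\GL_1(Q_1)\times\GL_1(Q_2)\times\GL_1(Q_3)\ \big|\ \Nrd q_1\cdot\Nrd q_2=\Nrd q_3\big\},\]
and we define a character $\nu\colon J_\lambda\to\Gm$ by $\nu(q_1,q_2,q_3)=\Nrd q_1$. For a field $F$ containing $L$, we define a homomorphism
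\[ I\colon J_\lambda(F)\to\Ho^3(F),\qquad h\mapsto(\nu(h),b,a).\]

The algebras $Q_1,Q_2,Q_3$ contain pure quaternions with squares $\lambda$, $b$, $\lambda b$. After multiplication by $\sqrt{-1}$, these elements have reduced norms $\lambda$, $b$, $\lambda b$. They form a point
\[ h_\lambda\in J_\lambda(L)\quad\text{with}\quad \nu(h_\lambda)=\lambda .\]
\end{construction}

\begin{lemma}\label{l:unramified}
For every $h\in J_\lambda(F)$, the class $I(h)$ has zero residue at every discrete valuation of $F$ that is trivial on $L$.
\end{lemma}

\begin{proof}
Let $\val$ be such a valuation, with residue field $\kappa$, and write $h=(q_1,q_2,q_3)$. The residue of $I(h)$ is $\val(\Nrd q_1)$ times the class of $Q_2\otimes_L\kappa$. So we may assume that $\val(\Nrd q_1)$ is odd. Then one of $\val(\Nrd q_2)$ and $\val(\Nrd q_3)$ is odd as well.

If $Q_i$ is not split by $\kappa$, then its norm form is anisotropic over $\kappa$, and so all its nonzero values over $F$ have even valuation. Hence $\kappa$ splits $Q_1$ and one of $Q_2,Q_3$. Since the three classes add up to $0$, it splits $Q_2$.
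\end{proof}

\section{From the norm principle to norm maps}
\label{s:reduction}

The goal of this section is to prove Theorem \ref{t:reduction-intro}. Let $L_1/K_1$ be a quadratic extension with Galois group $\{1,\sigma\}$ and with $\sqrt{-1}\in L_1$. Let $H$, $\wh H$ and $f$ be as in \eqref{e:hat}, defined over $K_1$. We assume given a point $g\in\wh H(L_1)$ such that
\begin{equation}\label{e:fails}
N_{L_1/K_1}(f(g))\notin f(\wh H(K_1)).
\end{equation}
Write $f(g)=(\lambda_1,\dots,\lambda_r)$. Let $a,b$ be variables, and set $K=K_1(a,b)$ and $L=L_1(a,b)$.

\begin{construction}\label{con:G}
Let $\wt G$ be the subgroup of $\wh H_K\times\prod_{i=1}^r R_{L/K}J_{\lambda_i}$ consisting of the tuples $(g',h_1,\dots,h_r)$ such that
\[ f(g')=\big(N_{L/K}\nu(h_1),\dots,N_{L/K}\nu(h_r)\big).\]
The reduced norms of the first two components of the $h_i$ define a surjective homomorphism $\wt G\to(R_{L/K}\Gm)^{2r}$. Its kernel is the product of $H_K$ and of $3r$ groups of the form $R_{L/K}\SL_1(Q)$. Thus $\wt G$ is connected and reductive, and its radical has dimension $4r$.

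Given points $c_i,c_i'$ of $R_{L/K}\Gm$ for $1\leqslant i\leqslant r$, take
\[ h_i=(c_i,c_i',c_ic_i'),\qquad g'=(N_{L/K}c_1,\dots,N_{L/K}c_r)\in C\subset\wh H .\]
These tuples form a central subtorus $P\cong(R_{L/K}\Gm)^{2r}$ of $\wt G$, which must be the radical. We set
\[G=\wt G/P.\]
This is a semisimple $K$-group, whose Dynkin diagram is that of $H$ together with $6r$ components $A_1$. By Hilbert's Theorem 90, the map $\wt G\to G$ is surjective on points with values in a local $K$-algebra.
\end{construction}

\begin{construction}\label{con:Phi}
Over $L$ we have $(R_{L/K}J_\lambda)_L=J_\lambda\times{}^\sigma\!J_\lambda$. Let $p$ be the projection to the first factor. The action of $\sigma$ on $L$-points interchanges the two factors, and on $(R_{L/K}J_\lambda)(K)=J_\lambda(L)$ the map $p$ is the identity. For a field $F$ containing $L$, consider the homomorphism
\[ \wt G(F)\to\Ho^3(F)^r,\qquad (g',h_1,\dots,h_r)\mapsto\big(I(p(h_1)),\dots,I(p(h_r))\big).\]
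It is trivial on $P(F)$, because there the elements $\nu(p(h_i))$ are squares. We obtain a homomorphism
\[\Phi\colon G(F)\to\Ho^3(F)^r.\]
The same formula, with \'etale cohomology, defines $\Phi$ functorially on all local $L$-algebras.

Finally, take $g'=g$ and $h_i=(h_{\lambda_i},1)\in J_{\lambda_i}(L)\times{}^\sigma\!J_{\lambda_i}(L)$. This is an $L$-point of $\wt G$. Let $y\in G(L)$ be its image. Then
\begin{equation}\label{e:Phi-y}
\Phi(y)=\big((\lambda_1,b,a),\dots,(\lambda_r,b,a)\big)\qquad\text{and}\qquad\Phi(\sigma(y))=0 .
\end{equation}
\end{construction}

\begin{theorem}[Theorem \ref{t:reduction-intro}]\label{t:reduction}
Assume \eqref{e:fails}, and let $G$ and $y$ be as above.
\begin{enumerate}
\item[\rm(a)] The class of $y\cdot\sigma(y)$ in the largest abelian quotient of $G(L)/R$ does not come from $G(K)$.
\item[\rm(b)] If $X$ is a smooth projective compactification of $G$, then $\CH_0(X)$ is not generated by the classes of $K$-points.
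\end{enumerate}
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{l:R-invariant}
The homomorphism $\Phi\colon G(L)\to\Ho^3(L)^r$ factors through $G(L)/R$.
\end{lemma}

\begin{proof}
Let $\varphi\in G(L(x))$ be defined at $x=0$ and at $x=1$. By Lemma \ref{l:unramified}, the class $\Phi(\varphi)$ has zero residue at every closed point of $\mathbb{P}^1_L$. Therefore it comes from a class $\alpha\in\Ho^3(L)^r$; see \cite[Part I, Section 10]{GMS}. Specializing at $0$ and at $1$, we obtain $\Phi(\varphi(0))=\alpha=\Phi(\varphi(1))$.
\end{proof}

\begin{lemma}\label{l:not-attained}
Let $z$ be a variable. There is no point $y'\in G(K((z)))$ such that $\Phi(y')=\Phi(y)$ in $\Ho^3(L((z)))^r$.
\end{lemma}

\begin{proof}
Suppose that $y'$ is such a point. We extend scalars from $K((z))$ to
\[\Omega=K_1((a))((b))((z)),\quad\text{and set}\quad \Omega'=\Omega\otimes_KL=L_1((a))((b))((z)).\]
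Lift $y'$ to $(g',h_1,\dots,h_r)\in\wt G(\Omega)$, where $g'\in\wh H(\Omega)$ and $h_i\in J_{\lambda_i}(\Omega')$.

Fix $i$, and set $e=\nu(h_i)/\lambda_i$. By \eqref{e:Phi-y} we have $(e,b,a)=0$ in $\Ho^3(\Omega')$. Up to a square in $\Omega'$, we can write
\[e=e_0\,a^{m_1}b^{m_2}z^{m_3}\quad\text{with } e_0\in L_1^\times\text{ and } m_1,m_2,m_3\in\{0,1\}.\]
Since $-1$ is a square, we have $(a,a)=(b,b)=0$, and so $(e_0z^{m_3},b,a)=0$. Taking the residues at $z$, $b$ and $a$ in turn, we see that $m_3=0$. Now specializing at $z=0$ and taking the residues at $b$ and $a$, we see that $e_0$ is a square in $L_1$. As $a,b\in\Omega$, it follows that $N_{\Omega'/\Omega}(e)$ is a square in $\Omega$.

This holds for every $i$. By the definition of $\wt G$, there is therefore an element $c\in C(\Omega)$ with
\[ f(g')=N_{L_1/K_1}(f(g))\cdot c^2 .\]
Thus $N_{L_1/K_1}(f(g))=f(g'c^{-1})\in f(\wh H(\Omega))$. Applying Lemma \ref{l:laurent}(a) three times, we conclude that $N_{L_1/K_1}(f(g))\in f(\wh H(K_1))$, contrary to \eqref{e:fails}.
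\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reduction}]
Let $B\subseteq\Ho^3(L)^r$ be the subgroup of those classes whose image in $\Ho^3(L((z)))^r$ lies in $\Phi\big(G(K((z)))\big)$. Then $\Phi(G(K))\subseteq B$. On the other hand, by \eqref{e:Phi-y} and Lemma \ref{l:not-attained},
\begin{equation}\label{e:not-in-B}
\Phi(y\cdot\sigma(y))=\Phi(y)+\Phi(\sigma(y))=\Phi(y)\notin B .
\end{equation}
By Lemma \ref{l:R-invariant}, the map $\Phi$ factors through the largest abelian quotient of $G(L)/R$. This proves (a).

To prove (b), let $\alpha\in\Ho^3(L(G))^r$ be the value of $\Phi$ at the generic point of $G_L$. By Lemma \ref{l:unramified} it is unramified over $L$. By the Bloch--Ogus theorem, $\alpha$ extends uniquely to every local ring of $X_L$, so it can be evaluated at the points of $X_L$. On the points of $G_L$ its value is given by $\Phi$. Evaluation at closed points followed by corestriction induces a homomorphism $\CH_0(X_L)\to\Ho^3(L)^r$; see \cite{Me08b}. Composing with base change, we obtain
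\[\Psi\colon\CH_0(X)\to\Ho^3(L)^r.\]

Let $x_0\in X(K)$. Since $X$ is smooth, there is a $K[[z]]$-point of $X$ with special point $x_0$ whose generic point $y'$ lies in $G$. The pullback of $\alpha$ to the henselian ring $L[[z]]$ is constant. Hence the image of $\Psi(x_0)$ in $\Ho^3(L((z)))^r$ is $\Phi(y')$, and $\Psi(x_0)\in B$.

However, $y+\sigma(y)$ is the base change to $L$ of a zero-cycle on $X$. By \eqref{e:not-in-B}, the value of $\Psi$ on this zero-cycle is not in $B$. So its class is not a linear combination of classes of $K$-points.
\end{proof}

\section{A torus split by a quaternion extension}
\label{s:torus}

We now turn to the construction of a group $H$ satisfying \eqref{e:fails}. The present section deals with its maximal torus.

In Hamilton's quaternion algebra over $\mathbb{Q}$, with orthonormal basis $1,\qi,\qj,\qk$, consider the Hurwitz order and its two-sided ideal of index $4$:
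\[ \cO=\Z^4+\Z\omega,\quad\text{where }\omega=\tfrac12(1+\qi+\qj+\qk),\qquad
\pp=\cO(1-\qi)=\Big\{(n_1,\dots,n_4)\in\Z^4\ \Big|\ \sum n_i\text{ is even}\Big\}.\]
We have $\pp^2=2\cO$. The lattice $\pp$ is the root lattice of type $D_4$, and $\cO$ is the weight lattice. The Weyl group $W$ consists of the signed permutations of the coordinates with an even number of sign changes.

Let $\Delta=\{\pm1,\pm\qi,\pm\qj,\pm\qk\}$ act by {\em left} multiplication, and let $v$ be the {\em right} multiplication by $\qi$. The elements $\qi,\qj\in\Delta$ and $v$ send $(n_1,n_2,n_3,n_4)$ to
\[(-n_2,n_1,-n_4,n_3),\qquad(-n_3,n_4,n_1,-n_2),\qquad(-n_2,n_1,n_4,-n_3),\]
respectively. Hence $\Delta\subset W$ and $v\in W$. The element $v$ commutes with $\Delta$, and
\begin{equation}\label{e:v}
v^2=-1,\qquad(1-v)\cO=\pp,\qquad(1-v)\pp=2\cO .
\end{equation}

\begin{construction}\label{con:T}
Let $E/k_0$ be a Galois extension with group $\Gamma=\Delta\times\langle\sigma\rangle$, where $\sigma$ has order $2$. Set $\ell_0=E^\Delta$. We let $\Gamma$ act on $\cO$ and $\pp$ through $\Delta$.

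Let $H_0$ be the split simply connected $k_0$-group of type $D_4$. We identify its center $Z$ with $\mu_2^2$, and use the notation \eqref{e:hat}, with $r=2$, for $H_0$ and for its inner forms. By a theorem of Gille \cite{Gille04} and Raghunathan \cite{Raghunathan}, every class in $\Ho^1(k_0,W)$ is the type of a maximal torus of $H_0$. So there is a maximal $k_0$-torus $T\subset H_0$, split by $E$, on whose root system $\Gamma$ acts as above.

Let $T^\ad=T/Z$. The character lattices of $T$ and $T^\ad$ are $\cO$ and $\pp$, and their cocharacter lattices are $\pp$ and $\cO$. The maximal torus $\wh T=T\cdot C$ of $\wh H_0$ fits into exact sequences
\begin{equation}\label{e:T-hat}
1\to T\to\wh T\xrightarrow{\ f\ }C\to1\qquad\text{and}\qquad1\to C\to\wh T\to T^\ad\to1 .
\end{equation}
Consider the torus $S=(R_{\ell_0/k_0}\wh T_{\ell_0})/T$, and set $k_1=k_0(S)$ and $\ell_1=\ell_0(S)$. Let
\[\eta\in\Ho^1(k_1,T)\]
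be the class of the generic fiber of the $T$-torsor $R_{\ell_0/k_0}\wh T_{\ell_0}\to S$.
\end{construction}

\begin{proposition}\label{p:eta}
The image of $\eta$ in $\Ho^1(\ell_1,\wh T)$ is zero, and $2\eta\neq0$.
\end{proposition}

Following the method of Colliot-Th\'el\`ene and Sansuc \cite{CTS}, we shall reduce this to a statement about lattices. For a homomorphism $\psi$ between $\Delta$-modules, not necessarily equivariant, we write $\mathrm{Tr}_\Delta(\psi)=\sum_{d\in\Delta}d\psi d^{-1}$.

\begin{lemma}\label{l:trace}
There do not exist $\psi\in\End_\Z(\cO)$ and $\psi'\in\Hom_\Delta(\cO,\pp)$ such that $2\cdot\id=\mathrm{Tr}_\Delta(\psi)+2\psi'$.
\end{lemma}

\begin{proof}
For $q\in\cO$, let $r_q\in\End_\Delta(\cO)$ be the right multiplication by $q$. Its trace is $4\,\mathrm{Re}(q)$. Since $\Delta$ spans the quaternion algebra, we have $\psi'=r_q$ with $q=\psi'(1)\in\pp$. Compose the supposed equality with $r_\omega$ and take traces. We obtain
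\[4=8\tr(r_\omega\psi)+8\,\mathrm{Re}(q\omega).\]
But $q\omega\in\pp\subset\Z^4$, so the right-hand side is divisible by $8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:eta}]
By construction, $\eta$ dies in $\Ho^1(k_1,R_{\ell_0/k_0}\wh T_{\ell_0})=\Ho^1(\ell_1,\wh T)$. It remains to show that $2\eta\ne0$.

Let $\Lambda$ and $M$ be the character lattices of $\wh T$ and $S$, and let $\pi\colon\Lambda\to\cO$ be the restriction to $T$. We have an exact sequence of $\Gamma$-lattices
\begin{equation}\label{e:M}
0\to M\to\Z[\langle\sigma\rangle]\otimes\Lambda\to\cO\to0,
\end{equation}
in which $1\otimes x+\sigma\otimes x'$ maps to $\pi(x+x')$. Applying $\Hom(\cO,-)$, we obtain a connecting map
\[\partial\colon\End_\Gamma(\cO)\to\Ho^1(\Gamma,\Hom(\cO,M)).\]

\smallskip
{\bf Claim 1:} $\ker\partial\subseteq2\Hom_\Delta(\cO,\pp)$.

\smallskip
A $\Gamma$-homomorphism from $\cO$ to the middle term of \eqref{e:M} has the form $(1+\sigma)\otimes\psi'$ with $\psi'\in\Hom_\Delta(\cO,\Lambda)$. Its image in $\End_\Gamma(\cO)$ is $2\pi\psi'$. The second sequence in \eqref{e:T-hat} shows that $\Lambda$ contains $\pp$, with quotient a lattice on which $\Delta$ acts trivially. Since $-1\in\Delta$, the map $\psi'$ takes values in $\pp$. On $\pp$ the map $\pi$ is the inclusion into $\cO$, and Claim 1 follows.

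\smallskip
{\bf Claim 2:} If $2\eta=0$, then $\partial(2\cdot\id)$ lies in the image of the corestriction from $\langle\sigma\rangle$ to $\Gamma$.

\smallskip
By Hilbert's Theorem 90 we have $\Ho^1(k_1,T)=\Ho^1\big(\Gamma,\Hom(\cO,E(S)^\times)\big)$. A splitting of \eqref{e:M} as a sequence of abelian groups gives a section of our torsor over $E$. Computing the cocycle of this section, we see that $\eta$ is, up to sign, the image of $\partial(\id)$ under the inclusion $M\subset E(S)^\times$.

Since the torus $S_E$ is split, there is an exact sequence of $\Gamma$-modules
\[1\to E^\times\times M\to E(S)^\times\to\Div(S_E)\to0 .\]
Apply $\Hom(\cO,-)$, and let $\partial'$ denote the connecting map followed by the projection $E^\times\times M\to M$. If $2\eta=0$, then
\[\partial(2\cdot\id)=\partial'(\varphi)\quad\text{for some }\varphi\in\Hom_\Gamma(\cO,\Div(S_E)).\]
The module $\Div(S_E)$ is a direct sum of permutation modules $\Z[\Gamma/\Gamma']$, and
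\[\Hom_\Gamma(\cO,\Z[\Gamma/\Gamma'])=\Hom_{\Gamma'}(\cO,\Z).\]
This group is zero unless $\Gamma'\subseteq\langle\sigma\rangle$, because no nontrivial element of $\Delta$ has eigenvalue $1$. Hence $\varphi$ takes values in a submodule of the form $\bigoplus_{d\in\Delta}dD_0$ with $D_0$ stable under $\sigma$. If $\varphi_0$ is the component of $\varphi$ in $D_0$, then $\varphi_0$ is $\sigma$-equivariant and $\varphi=\mathrm{Tr}_\Delta(\varphi_0)$. In other words, $\varphi$ is the corestriction of $\varphi_0$. As corestriction commutes with $\partial'$, Claim 2 follows.

\smallskip
Now suppose that $2\eta=0$. The module $\Hom(\cO,\Z[\langle\sigma\rangle]\otimes\Lambda)$ is free over $\Z[\langle\sigma\rangle]$. Therefore the connecting map $\End_\Z(\cO)\to\Ho^1(\langle\sigma\rangle,\Hom(\cO,M))$ is surjective. By Claim 2, we have $\partial(2\cdot\id)=\partial(\mathrm{Tr}_\Delta(\psi))$ for some $\psi\in\End_\Z(\cO)$. By Claim 1, this contradicts Lemma \ref{l:trace}.
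\end{proof}

\section{A group of type $D_4$}
\label{s:D4}

We keep the notation of Construction \ref{con:T}. Let $s,t$ be variables, and set $K_1=k_1(s,t)$ and $L_1=\ell_1(s,t)$. Our aim is the following.

\begin{proposition}\label{p:D4}
There exist an inner form $H$ of $H_0$ over $K_1$ and a point $g\in\wh H(L_1)$ such that $N_{L_1/K_1}(f(g))\notin f(\wh H(K_1))$.
\end{proposition}

We obtain $H$ by twisting $H_0$ twice, in Constructions \ref{con:H1} and \ref{con:H}.

\begin{construction}\label{con:H1}
Let $H_1$ be the twist of $H_0$ over $k_1$ by a cocycle $\tau$ with values in $T^\ad$, to be chosen below. Then $T$ is a maximal torus of $H_1$. The Galois group acts on its Weyl group through conjugation by $\Delta$, so it fixes every $w\in\langle v\rangle$. For such $w$, choose a representative $n_w\in H_1(\overline{k_1})$, and let
\[\eta_w\in\Ho^1(k_1,T)\]
be the class of the cocycle $\gamma\mapsto\gamma(n_w)n_w^{-1}$. Taking $n_{-1}=n_v^2$, we see that
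\begin{equation}\label{e:eta-w}
\eta_1=0\qquad\text{and}\qquad\eta_{-1}=(1+v)\eta_v .
\end{equation}

The commutator map $x\mapsto xn_vx^{-1}n_v^{-1}$ on $T$ factors through a $k_1$-homomorphism $c_v\colon T^\ad\to T$. On cocharacters it is $1-v\colon\cO\to\pp$, so by \eqref{e:v} it is an {\em isomorphism}. In terms of the untwisted Galois action, the cocycle defining $\eta_v$ is
\[\tau_\gamma\,\gamma(n_v)\,\tau_\gamma^{-1}\,n_v^{-1}=c_v(\tau_\gamma)\cdot\gamma(n_v)n_v^{-1}.\]
Hence $\eta_v$ runs through all of $\Ho^1(k_1,T)$ as $\tau$ varies. We choose $\tau$ so that
\[\eta_v=\eta .\]
\end{construction}

For $w\in\langle v\rangle$, the coset $\wh Tn_w\subset\wh H_1$ is defined over $k_1$. Let $F$ be an extension of $k_1$, and let $\delta\colon C(F)\to\Ho^1(F,T)$ be the connecting map of the first sequence in \eqref{e:T-hat}. A point $xn_w$ with $x\in\wh T(\overline F)$ is rational over $F$ if and only if $\gamma(n_w)n_w^{-1}=\gamma(x)^{-1}x$ for all $\gamma\in\Gal(\overline F/F)$. Consequently $\wh Tn_w$ has an $F$-point if and only if $\eta_w$ dies in $\Ho^1(F,\wh T)$, and
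\begin{equation}\label{e:delta}
\delta(f(m))=-\Res_{F/k_1}(\eta_w)\quad\text{for every $F$-point $m$ of $\wh Tn_w$.}
\end{equation}

By Proposition \ref{p:eta}, the coset $\wh Tn_v$ has an $\ell_1$-point. We fix such a point $m$, and set
\[\beta=N_{\ell_1/k_1}(f(m))\in C(k_1).\]
Since $\delta$ commutes with corestriction, \eqref{e:delta} gives
\begin{equation}\label{e:beta}
\delta(\beta)=-\Cor_{\ell_1/k_1}\Res_{\ell_1/k_1}(\eta)=-2\eta .
\end{equation}

Let $\Theta\subset T^\ad$ be the image of the $2$-torsion subgroup of $T$. It consists of the images of the points $\chi(-1)$, where $\chi$ runs through the cocharacter lattice $\pp$ of $T$. Thus $\Theta\cong\pp/2\cO\cong(\Z/2\Z)^2$. For $d\in\Delta$ we have $(d-1)\pp\subseteq\pp^2=2\cO$, so all points of $\Theta$ are rational over $k_1$. The group $\Theta$ acts on $\wh H_1$ by conjugation and preserves $f$.

\begin{lemma}\label{l:Theta}\
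\begin{enumerate}
\item[\rm(a)] The group $\wh H_1^\Theta$ is contained in $\wh T\cup\wh Tn_{-1}$.
\item[\rm(b)] For every $\theta\in\Theta$ we have $\theta(m)=\zeta_\theta\, m$ with $\zeta_\theta\in Z$.
\item[\rm(c)] The element $\beta$ does not lie in $f\big(\wh H_1^\Theta(k_1)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every root has odd inner product with some other root, so no root is trivial on $\Theta$. Hence the identity component of $\wh H_1^\Theta$ is $\wh T$, and $\wh H_1^\Theta$ normalizes $\wh T$. If $n$ is an element of the normalizer with image $w\in W$, then
\begin{equation}\label{e:commutator}
\chi(-1)\,n\,\chi(-1)^{-1}n^{-1}=\big((1-w)\chi\big)(-1)\quad\text{for }\chi\in\pp .
\end{equation}
So $n$ is fixed by $\Theta$ only if $(1-w)\pp\subseteq2\pp$.

Assume this, and let $\alpha$ be a root. Nonzero vectors of $2\pp$ have squared length at least $8$. The vector $\alpha-w\alpha$ has squared length at most $8$, with equality only when $w\alpha=-\alpha$. Thus $w\alpha=\pm\alpha$ for every root $\alpha$. The sign is the same for non-orthogonal roots, and the root system is irreducible. Hence $w=\pm1$.

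(b) By \eqref{e:v} we have $(1-v)\pp=2\cO$. So for $w=v$ the right-hand side of \eqref{e:commutator} has trivial image in $T^\ad$.

(c) Otherwise, by (a) together with \eqref{e:eta-w}, \eqref{e:delta} and \eqref{e:beta}, we would have $2\eta=0$ or $2\eta=(1+v)\eta$. In the second case $(1-v)\eta=0$, and again $2\eta=(1+v)(1-v)\eta=0$. This contradicts Proposition \ref{p:eta}.
\end{proof}

\begin{construction}\label{con:H}
Let $\theta_1,\theta_2$ be generators of $\Theta$. Set $K_1'=k_1(\sqrt s,\sqrt t)$, and let $\varepsilon_1,\varepsilon_2\in\Gal(K_1'/K_1)$ be the automorphisms that change the sign of $\sqrt s$ only and of $\sqrt t$ only. We define $H$ as the twist of $H_1$ over $K_1$ by the cocycle $\varepsilon_i\mapsto\theta_i$. Thus, for a field $F$ containing $K_1$,
\[\wh H(F)=\big\{g'\in\wh H_1(F\otimes_{K_1}K_1')\ \big|\ \varepsilon_i(g')=\theta_i(g')\text{ for }i=1,2\big\}.\]

Inside $\wh H_1$, the group $Z$ is the $2$-torsion of the central torus $C=\Gm^2$. So there is a point $\rho\in C(K_1')$, with coordinates in $\{1,\sqrt s,\sqrt t,\sqrt{st}\}$, such that $\varepsilon_i(\rho)=\zeta_{\theta_i}\rho$ for $i=1,2$. By Lemma \ref{l:Theta}(b),
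\[g=\rho\, m\]
is a point of $\wh H(L_1)$.
\end{construction}

\begin{proof}[Proof of Proposition \ref{p:D4}]
We have $f(g)=\rho^2f(m)$ with $\rho^2\in C(K_1)$. Hence
\[N_{L_1/K_1}(f(g))=\rho^4\beta=f(\rho^2)\,\beta .\]
It is therefore enough to show that $\beta\notin f\big(\wh H(k_1((s))((t)))\big)$. We shall remove the two variables one at a time by means of Lemma \ref{l:laurent}(b).

Set $J_1=\wh H_1^{\theta_2}$. This is the centralizer of a semisimple element in a reductive group with simply connected derived subgroup. By Steinberg's theorem \cite[Theorem 8.1]{Steinberg}, it is a connected reductive $k_1$-group. By Lemma \ref{l:Theta}(a), every cocharacter of $H_1^\Theta$ takes values in $T$, and $T$ is anisotropic over $k_1$. So Lemma \ref{l:laurent}(b) applies to $J_1$ and $\theta_1$, with $x=\sqrt s$.

Set $\kappa=k_1((s))$, and let $J$ be the twist of $\wh H_1$ over $\kappa$ by the cocycle $\varepsilon_1\mapsto\theta_1$. Then $\theta_2$ is a $\kappa$-automorphism of $J$, and
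\[J^{\theta_2}(\kappa)=\big\{g'\in J_1\big(k_1((\sqrt s))\big)\ \big|\ \varepsilon_1(g')=\theta_1(g')\big\}.\]
The previous paragraph gives the following statement.
\begin{equation}\label{e:first-step}
\begin{gathered}
\text{If $g'\in J^{\theta_2}(\kappa)$ and $f(g')\in C(k_1)$,}\\
\text{then $g'\in J_1\big(k_1[[\sqrt s]]\big)$ and $f(g')\in f\big(\wh H_1^\Theta(k_1)\big)$.}
\end{gathered}
\end{equation}

Let $\chi$ be a $\kappa$-cocharacter of $J^{\theta_2}$ with $f\circ\chi$ trivial. By \eqref{e:first-step}, the point $\chi(s)$ is integral. Its eigenvalues in a faithful representation of $J_1$ are then units, and they are also powers of $s$. Hence $\chi$ is trivial. This shows that Lemma \ref{l:laurent}(b) applies to $J$ and $\theta_2$, with $x=\sqrt t$.

Now suppose that $\beta=f(g'')$ for some $g''\in\wh H(\kappa((t)))$. Then $g''$ is a point of $J(\kappa((\sqrt t)))$ with $\varepsilon_2(g'')=\theta_2(g'')$. By Lemma \ref{l:laurent}(b), there is a point $g'\in J^{\theta_2}(\kappa)$ with $f(g')=\beta$. By \eqref{e:first-step} we obtain $\beta\in f\big(\wh H_1^\Theta(k_1)\big)$, which contradicts Lemma \ref{l:Theta}(c).
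\end{proof}

\section{Non-existence of norm maps}
\label{s:proofs}

It remains to put together the results of Sections \ref{s:reduction} and \ref{s:D4}.

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:cycles}]
If $\sqrt{-1}\notin\ell$, we replace $\ell/k$ by the quadratic extension $\ell(\sqrt{-1})/k(\sqrt{-1})$. So we may assume that $\sqrt{-1}\in\ell$.

Let $E$ be the field of rational functions over $\ell$ in $8$ variables. Let $\Delta$ permute the variables simply transitively, and let $\sigma$ act on the coefficients. Set $k_0=E^\Gamma$ with $\Gamma=\Delta\times\langle\sigma\rangle$. Then $k_0$ is finitely generated over $k$, and $\ell_0=E^\Delta=k_0\otimes_k\ell$.

Construction \ref{con:T} and Proposition \ref{p:D4} now give a finitely generated extension $K_1/k$ with $L_1=K_1\otimes_k\ell$, a $K_1$-group $H$ of type $D_4$, and a point $g$ satisfying \eqref{e:fails} with $r=2$. The group $G$ of Construction \ref{con:G} has type $D_4+12A_1$. Theorems \ref{t:main} and \ref{t:cycles} are parts (a) and (b) of Theorem \ref{t:reduction} for this group.
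\end{proof}

\begin{proof}[Proof of Corollary \ref{c:rational}]
Let $K$, $L$ and $G$ be as in Theorem \ref{t:main}, and let $x_1,\dots,x_n$ be a transcendence basis of $K/k$. Set $K_0=k(x_1,\dots,x_n)$ and $L_0=\ell(x_1,\dots,x_n)$. Then $K/K_0$ is finite and $L=K\otimes_{K_0}L_0$. The $K_0$-group $G_0=R_{K/K_0}G$ is semisimple. We have $G_0(K_0)=G(K)$ and $G_0(L_0)=G(L)$, compatibly with the action of $\sigma$. Likewise, rational maps $\mathbb{A}^1_{L_0}\dashrightarrow G_0$ defined at $0$ and $1$ are the same as rational maps $\mathbb{A}^1_L\dashrightarrow G$ defined at $0$ and $1$. Hence $G_0(L_0)/R=G(L)/R$, and the corollary follows from Theorem \ref{t:main}.
\end{proof}

\end{document}
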